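\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thm}{Main Theorem}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bu}{\mathbf u}
\newcommand{\bff}{\mathbf f}
\newcommand{\lexc}{\le_{\rm exc}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}

\begin{document}
\title[Vojta's abc conjecture outside a differential hypersurface]{Vojta's abc conjecture for entire curves outside a differential hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\it Mathematics Subject Classification}: Primary 32H30; Secondary 32Q45, 30D35, 12H05}

\begin{abstract}
We prove the inequality of Vojta's abc conjecture, with coefficient one and in every dimension, for all entire curves that do not solve one fixed algebraic differential equation. No ramification is assumed. For the coordinate hyperplanes and one further hypersurface in $\PP^n$, we show that the multiplicity required in the theorem of Ru and Wang can always be taken to be $O(\epsilon^{-4n^2})$, and $O(\epsilon^{-1})$ under a condition on logarithmic derivatives. As an application, the entire curves in any smooth Campana orbifold of general type satisfy a common algebraic differential equation.
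\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety, $D$ a reduced divisor on $X$, and $f:\CC\to X$ a non-constant entire curve not contained in $D$. We write $T_{L,f}(r)$ for the characteristic function with respect to a divisor $L$. The truncated counting function $N^{(1)}_f(D,r)$ counts each point of $f^{-1}(D)$ once, and $\lexc$ denotes an inequality valid for $r$ outside a set of finite measure. Our subject is the following conjecture (see \cite{Vojta}).

\smallskip
\noindent{\bf Vojta's abc conjecture.} {\it Suppose that $D$ has simple normal crossings and that $A$ is ample. For every $\epsilon>0$ there is a proper Zariski closed subset $Z\subset X$ such that every non-constant entire curve not contained in $Z$ satisfies}
\begin{equation}\label{abc}
T_{K_X+D,f}(r)\lexc N^{(1)}_f(D,r)+\epsilon T_{A,f}(r).
\end{equation}

Guo, Hou and Xie \cite{GHX} have recently proved this for surfaces, and a proof of the arithmetic analogue has been announced in \cite{OAI}. In higher dimension, consider $X=\PP^n$ and $D=D_0+[G=0]$, where $D_0$ is the sum of the coordinate hyperplanes $H_0,\dots,H_n$. Zariski dense curves omitting $D_0$ were treated by Noguchi, Winkelmann and Yamanoi \cite{NWY}. Ru and Wang \cite{RW}, extending the case $n=2$ of Guo and Wang \cite{GW}, allowed $f$ to meet $D_0$. Call $f$ {\it $\ell$-ramified} if all its intersections with each $H_i$ have multiplicity at least $\ell$. Their Main Theorem provides $\ell$ and $Z$, depending on $G$ and $\epsilon$, such that
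\begin{equation}\label{RWineq}
\begin{gathered}
N_{G(\bff)}(0,r)-N^{(1)}_{G(\bff)}(0,r)\lexc\epsilon T_f(r),\\
(\deg G-\epsilon)T_f(r)\lexc N^{(1)}_{G(\bff)}(0,r)
\end{gathered}
\end{equation}
for all $\ell$-ramified $f$ not contained in $Z$. Here $\bff=(f_0,\dots,f_n)$ is a reduced representation of $f$. In their proof, the intersections with $D_0$ are counted with a large coefficient depending on $\epsilon$, and the ramification absorbs this term. The conjecture predicts the coefficient one.

We obtain this coefficient when the exceptional set is allowed to lie in a jet space, and we bound the coefficient for the remaining curves. Put $u_i=f_i/f_0$ and $\bu^a=u_1^{a_1}\cdots u_n^{a_n}$ for $a\in\ZZ^n$. Let $\mathcal F_f$ be the field generated over $\CC$ by the functions $u_i'/u_i$ and all their derivatives. A {\it differential polynomial} in $y_1,\dots,y_n$ is a polynomial in finitely many of the $y_i^{(j)}$, $j\ge0$.

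\begin{thm}
Let $n\ge2$, and let $G\in\CC[x_0,\dots,x_n]$ be homogeneous of degree $d\ge1$ without repeated factors. Suppose that $[G=0]$ is in general position with $H_0,\dots,H_n$, so that every $x_i^d$ occurs in $G$. Let $0<\epsilon<1$. For non-constant $f:\CC\to\PP^n$ not contained in $D_0\cup[G=0]$, consider the inequality
\begin{equation}\label{main}
(d-\epsilon)T_f(r)\lexc N^{(1)}_{G(\bff)}(0,r)+\kappa\,N^{(1)}_f(D_0,r).
\end{equation}
There is an effectively computable constant $C$, depending only on $n$ and $d$, for which the following hold.
\begin{itemize}
\item[\rm(a)] Suppose that $D_0+[G=0]$ has simple normal crossings. There is a nonzero differential polynomial $P$ over $\CC$, depending only on $G$ and $\epsilon$, such that \eqref{main} holds with $\kappa=1$ whenever $P(u_1,\dots,u_n)\not\equiv0$.
\item[\rm(b)] Suppose that $f$ is Zariski dense and that every monomial $\bu^a$ lying in $\mathcal F_f$ satisfies $T_{\bu^a}(r)\lexc o(T_f(r))$. Then \eqref{main} holds with $\kappa=C$.
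\item[\rm(c)] There is an explicit proper Zariski closed subset $Z\subset\PP^n$, given in \eqref{Z}, such that \eqref{main} holds with $\kappa=C\epsilon^{1-4n^2}$ for every $f$ not contained in $Z$.
\end{itemize}
\end{thm}

An inequality of the shape (c), with an effective but unspecified $\kappa$, is implicit in \cite[Section 4]{RW}. What is new in (c) is the rate, whose exponent does not depend on $G$. In (a) and (b) the dependence on $\epsilon$ disappears. For ramified curves we get the following sharpening of the theorem of Ru and Wang.

\begin{theorem}\label{ramified}
Let $G$ and $\epsilon$ be as in the Main Theorem. For a suitable $C=C(n,d)$, both inequalities \eqref{RWineq} hold for a non-constant $\ell$-ramified curve $f$ in each of the following cases.
\begin{itemize}
\item[\rm(a)] $\ell>(n+1)/\epsilon$, the divisor $D_0+[G=0]$ has simple normal crossings, and $f$ does not solve a certain nontrivial algebraic differential equation depending only on $G$ and $\epsilon$.
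\item[\rm(b)] $\ell\ge C/\epsilon$, and $f$ is as in part {\rm(b)} of the Main Theorem.
\item[\rm(c)] $\ell\ge C\epsilon^{-4n^2}$, and $f$ is not contained in a certain explicit proper Zariski closed set depending only on $G$ and $\epsilon$.
\end{itemize}
In {\rm(c)} one cannot take $\ell<1/\epsilon$, whatever the exceptional set.
\end{theorem}

Part (a) of the Main Theorem holds on every variety. Let $J_kX$ be the space of $k$-jets of germs $(\CC,0)\to X$, and let $j_kf:\CC\to J_kX$ be the lift of $f$.

\begin{theorem}\label{general}
Let $X$ be a smooth complex projective variety, $D$ a simple normal crossing divisor, and $A$ an ample divisor. For every $\epsilon>0$ there are $k$ and a proper Zariski closed subset $Z\subset J_kX$ such that \eqref{abc} holds for every non-constant entire curve $f$ with $j_kf(\CC)\not\subset Z$.
\end{theorem}

Now let $\Delta=\sum(1-1/m_i)D_i$ be an orbifold divisor with simple normal crossing support. An {\it orbifold entire curve} is an entire curve, not contained in this support, that meets each $D_i$ only with multiplicity at least $m_i$. Campana's conjecture asks for a common algebraic equation for such curves when $K_X+\Delta$ is big. We obtain a common differential equation, however small the $m_i$ are.

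\begin{theorem}\label{orbifold}
If $K_X+\Delta$ is big, then for some $k$ a proper Zariski closed subset of $J_kX$ contains the lifts of all non-constant orbifold entire curves in $(X,\Delta)$.
\end{theorem}

\noindent{\bf Remarks.}
\begin{enumerate}
\item We do not prove the full conjecture. For $\dim X\ge3$, Theorem \ref{general} leaves \eqref{abc} open for the solutions of one differential equation. We also do not close the gap between $\epsilon^{-1}$ and $\epsilon^{-4n^2}$ in Theorem \ref{ramified}(c).
\item The closest antecedents of Theorem \ref{general} are Demailly's existence theorem for jet differentials \cite{Dem} (see also \cite{Cad}), which gives the case $D=0$, and \cite[Theorem 2.1]{GHX}, which shows on surfaces that failure of \eqref{abc} forces a differential equation. The idea of using the degree of a typical monomial in many derivatives goes back to \cite{Dem}. It is also used in \cite{GHX}, where its role in \cite{OAI} is described. Our proof uses it through an elementary count of linear conditions.
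\item The orbifold jet differentials of \cite{CDR} can all vanish on an orbifold of general type, as shown there. They therefore cannot give Theorem \ref{orbifold}.
\item The hypothesis in (b) is much weaker than the absence of differential equations. It allows arbitrary equations among the $u_i'/u_i$, and it holds for every Zariski dense curve with $N_f^{(1)}(D_0,r)=o(T_f(r))$.
\end{enumerate}

Section \ref{motivation} explains the method on rational curves. Section \ref{prelim} collects the tools. Theorem \ref{general} is proved in Section \ref{jets}, and Section \ref{torus} estimates multiple zeros on the torus. The Main Theorem is proved in Section \ref{proofmain}, and Theorems \ref{ramified} and \ref{orbifold} in Section \ref{last}.

\section{Motivation through the rational case}\label{motivation}

This section is not used in the proofs.

\subsection{The rational case}
A polynomial curve $\bff$ of degree $e$ in $\PP^n$ depends on about $(n+1)e$ parameters. A contact of order $c$ with $D$ at an unspecified point imposes $c-1$ conditions. Thus \eqref{abc} says that the conditions hardly outnumber the parameters:
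\[
\sum_{z}(c_z-1)\le(n+1+\epsilon)e .
\]
Suppose that $P$ is a differential polynomial of degree at most $(n+1+\epsilon)M$ which vanishes to order $(c-1)M$ along every germ with contact of order $c$. If $P(\bff)\not\equiv0$, this inequality follows by counting the zeros of $P(\bff)$.

\subsection{Motivation for the proof of the Main Theorem}
Give each $j$-th derivative the weight $j+1$, and count a monomial of weight $w$ with mass $e^{-\beta w}$, where $\beta$ is small. The mean degree of a monomial is then about $(n+1)\beta^{-1}\log\beta^{-1}$. Vanishing on a set of jets of codimension $c$ imposes conditions of relative mass about $\beta^c$. Vanishing there to order $L$ costs about $\beta^{c-1}e^{\beta L}$. So $L$ can be almost $(c-1)\beta^{-1}\log\beta^{-1}$, which is the required ratio.

For (b) and (c) we make the same count modulo all differential relations among the $u_i'/u_i$. The auxiliary function is then a polynomial in $\bu$ with coefficients of small height. If it vanishes identically, some monomial in $\bu$ has small height, and we pass to a subtorus as in \cite{GNSW,RW}.

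\section{Nevanlinna theory and differential polynomials}\label{prelim}

\subsection{Two results from Nevanlinna theory}
In the proofs, inequalities between Nevanlinna functions are understood outside a set of $r$ of finite measure. The error terms may depend on $f$ and on all data already fixed. We write $T$ for $T_{A,f}(r)$, or for $T_f(r)$ on $\PP^n$. By the logarithmic derivative lemma, if $h\not\equiv0$ is meromorphic and $T_h=O(T)$, then the proximity function of $(h'/h)^{(j)}$ at infinity is $o(T)$. This includes the case $T=O(\log r)$, since $h$ is then rational and the proximity function is bounded.

A {\it jet differential} with values in a line bundle $L$ is given in local coordinates by a polynomial in the $x_i^{(j)}$, $j\ge1$, whose coefficients are holomorphic sections of $L$. We do not require homogeneity. A {\it logarithmic} jet differential along $D$ may also involve the $(\log x_i)^{(j)}$, $j\ge1$, where $x_i$ defines a component of $D$. Those of bounded order and weight form a locally free sheaf. The next lemma is standard; compare \cite[Theorem 3.1]{HVX}.

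\begin{lemma}\label{jetlemma}
Let $\omega$ be a global logarithmic jet differential along $D$ with values in $L$. Let $f$ be a non-constant entire curve not contained in $D$. If $\omega(f)\not\equiv0$ and its poles have order at most $M$, then
\[
-T_{L,f}(r)\le M N^{(1)}_f(D,r)+o(T).
\]
\end{lemma}
\begin{proof}
Cover $X$ by finitely many compact sets, each lying in a chart adapted to $D$ whose coordinates $x_i$ are rational functions. On each of them, $\|\omega(f)\|$ is bounded by a polynomial in the $|(\log x_i(f))^{(j)}|$, where $j\ge1$ and $x_i(f)\not\equiv0$. Hence the mean of $\log^+\|\omega(f)\|$ on $|z|=r$ is $o(T)$. The poles of $\omega(f)$ lie in $f^{-1}(D)$, so Jensen's formula gives the assertion.
\end{proof}

We use the truncated Borel lemma in the following form.

\begin{theorem}[{\cite[Theorem 2.1]{RW04}}]\label{borel}
Let $\phi_1,\dots,\phi_q$, $q\ge2$, be entire functions without common zeros whose sum is zero. Suppose that no non-empty proper subsum vanishes identically. Then $\phi=[\phi_1:\dots:\phi_q]$ satisfies
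\[
T_\phi(r)\lexc\sum_{i=1}^q N^{(q)}_{\phi_i}(0,r)+o(T_\phi(r))+O(1),
\]
where $N^{(q)}$ is the counting function truncated at level $q$.
\end{theorem}

\subsection{Counting monomials}
Fix $0<\beta<1$. For a function $\varphi$ on $\mathbb R$, put
\[
\widehat\varphi=\beta\int_{\mathbb R}\varphi(t)e^{-\beta t}\,dt .
\]
Replacing $\varphi(t)$ by $\varphi(t+c)$ multiplies $\widehat\varphi$ by $e^{\beta c}$. If $\widehat\varphi>\widehat\psi$, then $\varphi(t)>\psi(t)$ for some $t$.

Let $\mathcal B\ne0$ be a commutative $\CC$-algebra with generators $Y_1,Y_2,\dots$ of weights $w_i>0$, where $\sum e^{-\beta w_i}<\infty$. Let $\mathcal B_t$ be the span of the monomials of weight at most $t$, and put $h(t)=\dim\mathcal B_t$. Order the formal monomials by weight, breaking ties lexicographically. Call a monomial {\it standard} if, in $\mathcal B$, it is not a linear combination of smaller ones. The standard monomials of weight at most $t$ form a basis of $\mathcal B_t$. So, if a standard monomial of weight $w$ is given the {\it mass} $e^{-\beta w}$, the total mass is $\widehat h<\infty$.

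\begin{lemma}\label{markov}
Let $J$ be a non-empty set of indices, put $\mu_J=\sum_{i\in J}(e^{\beta w_i}-1)^{-1}$, and let $s>0$. The standard monomials of degree greater than $s\mu_J$ in the variables $Y_i$, $i\in J$, have total mass at most $\widehat h/s$.
\end{lemma}
\begin{proof}
A divisor of a standard monomial is standard. Division by $Y_i^k$ therefore shows that the standard monomials divisible by $Y_i^k$ have mass at most $e^{-\beta w_ik}\,\widehat h$. Summing over $k\ge1$ and $i\in J$, we see that the mean degree in these variables is at most $\mu_J$. Now apply Markov's inequality.
\end{proof}

Comparison with an integral gives
\begin{equation}\label{meandegree}
\sum_{j\ge1}\frac1{e^{\beta j}-1}\le\frac1\beta\Big(\log\frac1\beta+2\Big).
\end{equation}

\subsection{Removing a scalar factor}
Let $g$ be a differential indeterminate. The monomial $g^{[\alpha]}=\prod_{j\ge0}(g^{(j)})^{\alpha_j}$ has degree $|\alpha|=\sum\alpha_j$ and weight $\sum(j+1)\alpha_j$.

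\begin{lemma}\label{top}
Let $\Psi(g)=\sum_\alpha\Psi_\alpha g^{[\alpha]}$ be a differential polynomial with coefficients in a differential ring $\mathcal R$.
\begin{itemize}
\item[\rm(i)] If $\alpha$ has maximal weight among the indices with $\Psi_\alpha\ne0$, and $s\in\mathcal R$, then the coefficient of $g^{[\alpha]}$ in $\Psi(sg)$ is $s^{|\alpha|}\Psi_\alpha$.
\item[\rm(ii)] Let $\mathcal R$ be the ring of holomorphic germs at $z_0$. If $\ord_{z_0}\Psi(g)\ge M$ for every germ $g$ with $g(z_0)\ne0$, then $\ord_{z_0}\Psi_\alpha\ge M$ for every $\alpha$.
\end{itemize}
\end{lemma}
\begin{proof}
By Leibniz's rule, $(sg)^{[\alpha]}$ equals $s^{|\alpha|}g^{[\alpha]}$ plus terms of smaller weight in $g$. This gives (i). For (ii), assume $\Psi\ne0$ and let $\nu=\min_\alpha\ord_{z_0}\Psi_\alpha$. The coefficient of $(z-z_0)^\nu$ in $\Psi(g)$ is a nonzero polynomial in the numbers $g^{(j)}(z_0)$. Hence $\nu\ge M$.
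\end{proof}

\section{The abc theorem outside a differential hypersurface}\label{jets}

\begin{proposition}\label{auxiliary}
Let $Y_1,\dots,Y_s$ be constructible subsets of $J_b\PP^n$, with $Y_i$ of codimension at least $c_i\ge2$. Let $\delta>0$. For every sufficiently large integer $M$, there are $\mu\le(n+1+\delta)M$ and a nonzero jet differential $\omega$ on $\PP^n$ with values in $\mathcal O(\mu)$ such that
\[
\ord_0\omega(\gamma)\ge(c_i-1)M
\]
for every $i$ and every germ $\gamma$ whose $b$-jet lies in $Y_i$.
\end{proposition}
\begin{proof}
Choose $0<\rho<1$ with $(n+1)\frac{1+\rho}{1-\rho}<n+1+\delta$. Define $\beta\in(0,1)$ by
\[
\beta M=(1-\rho)\log(1/\beta).
\]
Then $\beta\to0$ as $M\to\infty$. Let $\mathcal B$ be the polynomial ring in the variables $X_l^{(j)}$, $0\le l\le n$, $j\ge0$, where $X_l^{(j)}$ has weight $j+1$. Its derivation $\partial$ maps $\mathcal B_t$ into $\mathcal B_{t+1}$. Put $h(t)=\dim\mathcal B_t$.

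We may assume that each $Y_i$ is non-empty. Let $\widetilde Y_i\subset\CC^{(n+1)(b+1)}$ be the Zariski closure of its inverse image in $J_b(\CC^{n+1}\setminus\{0\})$. It has codimension at least $c_i$. Let $I_i\subset\mathcal B$ be the ideal generated by its equations, and let $h_i(t)$ be the dimension of the image of $\mathcal B_t$ in $\mathcal B/I_i$.

The variables with $j>b$ contribute the same factor to $\widehat h_i$ and to $\widehat h$. The other variables contribute $O(\beta^{-\dim\widetilde Y_i})$ to $\widehat h_i$, because the Hilbert function of $\widetilde Y_i$ is $O((1+t)^{\dim\widetilde Y_i})$. To $\widehat h$ they contribute
\[
\prod_{j=1}^{b+1}(1-e^{-\beta j})^{-(n+1)}\ge\prod_{j=1}^{b+1}(\beta j)^{-(n+1)}.
\]
Therefore $\widehat h_i=O(\beta^{c_i})\,\widehat h$.

On $P\in\mathcal B_t$ we impose the linear conditions
\begin{equation}\label{conditions}
\partial^jP\in I_i\qquad(1\le i\le s,\quad0\le j<(c_i-1)M).
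\end{equation}
Their number is at most $\psi(t)=\sum_{i,j}h_i(t+j)$, and
\[
\widehat\psi\le\sum_i\beta^{-1}e^{\beta(c_i-1)M}\,\widehat h_i
=\sum_iO\big(\beta^{\rho(c_i-1)}\big)\,\widehat h=O(\beta^\rho)\,\widehat h .
\]
Let $\varphi(t)$ be the number of monomials of weight at most $t$ and degree at most $(n+1+\delta)M$. For large $M$, Lemma \ref{markov} and \eqref{meandegree} give $\widehat\varphi\ge\frac{\rho}{1+\rho}\widehat h>\widehat\psi$. Thus $\varphi(t)>\psi(t)$ for some $t$, and \eqref{conditions} has a solution $P\ne0$ of degree at most $(n+1+\delta)M$.

Write $P(gX)=\sum_\alpha P_\alpha(X)g^{[\alpha]}$. Choose $\alpha$ of maximal weight with $P_\alpha\ne0$, and put $\mu=|\alpha|\le\deg P$. For another differential indeterminate $v$, Lemma \ref{top}(i) gives $P_\alpha(vX)=v^\mu P_\alpha(X)$. Hence $P_\alpha$ defines a nonzero jet differential $\omega$ with values in $\mathcal O(\mu)$.

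Let $X(z)$ lift a germ $\gamma$ whose $b$-jet lies in $Y_i$. For every germ $g$ with $g(0)\ne0$, the product $gX$ is also a lift, so $\ord_0P(gX)\ge(c_i-1)M$ by \eqref{conditions}. Lemma \ref{top}(ii) gives the same bound for $P_\alpha(X)$.
\end{proof}

\begin{lemma}\label{divisible}
Let $\omega$ be a jet differential on a polydisc centered at the origin. If $\ord_0\omega(\gamma)\ge M$ for every germ $\gamma$ centered on $\{x_1=0\}$, then $x_1^M$ divides $\omega$.
\end{lemma}
\begin{proof}
Assume $\omega\ne0$, and write $\omega=x_1^\nu\omega'$ with $\nu$ maximal. A general germ centered on $\{x_1=0\}$ is transverse to this hyperplane, and $\omega'(\gamma)$ does not vanish at $0$. Thus $\nu=\ord_0\omega(\gamma)\ge M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $n=\dim X$, and let $D_1,\dots,D_q$ be the components of $D$. A {\it stratum} is an irreducible component of an intersection of some of the $D_i$. Embed $X$ by a very ample multiple $L$ of $A$. A general linear projection gives a finite map $\pi:X\to\PP^n$ that is \'etale at a chosen point of each stratum. Its ramification divisor $R=\sum(\rho_\nu-1)R_\nu$, where $\rho_\nu\ge2$, contains no stratum, and
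\begin{equation}\label{hurwitz}
K_X\sim R-(n+1)L.
\end{equation}

Fix $\delta>0$ and an integer $b\ge2$ with $b\ge\rho_\nu$ for all $\nu$. We apply Proposition \ref{auxiliary} to the following finitely many sets.
\begin{itemize}
\item For each $\nu$, take the $b$-jets having contact at least $\rho_\nu$ with $\pi(R_\nu)$ at a smooth point. This set has codimension $\rho_\nu$.
\item For each $e\in\{0,\dots,b\}^q$ with $|e|=\sum e_i\ge2$, let $W_e\subset J_bX$ be defined by $\ord_0\gamma^*D_i\ge e_i$ for all $i$. It is empty or has codimension $|e|$. Take its image in $J_b\PP^n$, which has codimension at least $|e|$.
\end{itemize}
We choose $M$ divisible by $b$, and obtain $\omega$ and $\mu$. Put $M'=(1-1/b)M$.

Near a general point of $R_\nu$, the map $\pi$ has the form $(x_1^{\rho_\nu},x_2,\dots,x_n)$. By Lemma \ref{divisible}, $\pi^*\omega$ is divisible by $s_R^M$, where $s_R$ is the canonical section of $R$. So $\omega_1=\pi^*\omega/s_R^M$ is a nonzero jet differential with values in $\mu L-MR$. We claim that
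\begin{equation}\label{small}
\ord_0\omega_1(\gamma)\ge(|e|-1)M\quad\text{if the $b$-jet of $\gamma$ lies in }W_e.
\end{equation}
This holds by construction when $\gamma(0)\notin R$. Otherwise translate $\gamma$ along the stratum in local coordinates. Since $R$ contains no stratum, $\gamma$ is a limit of germs in $W_e$ centered outside $R$, and \eqref{small} follows by continuity. The bound is trivial when $|e|\le1$.

Next we allow arbitrary contact orders. Let $\gamma$ be a germ not contained in $D$. For each local coordinate $x_i$ defining a component of $D$ at $\gamma(0)$, write
\[
x_i(\gamma(z))=z^{bk_i+e_i}h_i(z),\qquad 0\le e_i<b,\quad h_i(0)\ne0.
\]
Choose pairwise distinct nonzero numbers $a_{il}$, and define $\gamma_\tau$ by replacing these coordinates with
\[
z^{e_i}\prod_{l=1}^{k_i}(z-\tau a_{il})^b\,h_i(z).
\]
For small $\tau\ne0$, \eqref{small} shows that $\omega_1(\gamma_\tau)$ has order at least $(|e|-1)M$ at $0$, and at least $(b-1)M=bM'$ at each point $\tau a_{il}$. Letting $\tau\to0$, Hurwitz's theorem gives
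\begin{equation}\label{allcontacts}
\ord_0\omega_1(\gamma)\ge(|e|-1)M+bM'\sum_ik_i\ge M'\ord_0\gamma^*D-M.
\end{equation}

We now show that $\omega_2=\omega_1/s_D^{M'}$ is a logarithmic jet differential along $D$. By local freeness it suffices to check this at smooth points of $D$. There let $D=\{x_1=0\}$, and pull back by $x_1=y^b$. By \eqref{small} and Lemma \ref{divisible}, the pullback of $\omega_1$ is $y^{bM'}$ times a holomorphic jet differential. The latter is a polynomial with holomorphic coefficients in
\[
(\log y)^{(j)}=b^{-1}(\log x_1)^{(j)},\quad x_2^{(j)},\dots,x_n^{(j)}\qquad(j\ge1).
\]
So the coefficients of $\omega_1$ in these variables become divisible by $y^{bM'}$ after the substitution. They are therefore divisible by $x_1^{M'}$, as required.

Let $k$ be the order of $\omega_1$. Let $Z\subset J_kX$ be the union of the zero set of $\omega_1$ and the jets centered on $D$. If $j_kf(\CC)\not\subset Z$, then $\omega_2(f)\not\equiv0$, and its poles have order at most $M$ by \eqref{allcontacts}. Lemma \ref{jetlemma} gives
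\[
MT_{R,f}(r)+M'T_{D,f}(r)-\mu T_{L,f}(r)\le MN^{(1)}_f(D,r)+o(T).
\]
Dividing by $M$ and using \eqref{hurwitz}, we obtain
\[
T_{K_X+D,f}(r)\le N^{(1)}_f(D,r)+\delta T_{L,f}(r)+b^{-1}T_{D,f}(r)+o(T).
\]
This yields \eqref{abc} when $\delta$ and $1/b$ are small in terms of $\epsilon$, $A$, $L$ and $D$.
\end{proof}

\section{Multiple zeros on the torus}\label{torus}

From now on $G$ is as in the Main Theorem, and $\widetilde G=G(1,x_1,\dots,x_n)=\sum c_a\mathbf x^a$. The letter $C$ denotes effectively computable constants depending only on $n$ and $d$. Let $Z_*$ be the union of $D_0$ and the zero sets of all non-empty subsums of the terms of $G$. We assume that $f$ is non-constant and not contained in $Z_*$. Put
\[
S=f^{-1}(D_0),\qquad\chi=N^{(1)}_f(D_0,r),\qquad\xi_i=u_i'/u_i .
\]
The poles of the $\xi_i$ are simple and lie in $S$. Let $\Sigma$ be the set of multiple zeros of $\widetilde G(\bu)$ outside $S$. Its counting function, without multiplicities, is denoted by $N_\Sigma$.

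\subsection{Subtori}
Let $\Lambda\subsetneq\ZZ^n$ be a saturated sublattice of rank $\rho$ and covolume $|\Lambda|$, with the convention $|\{0\}|=1$. We identify $\Gamma=\ZZ^n/\Lambda$ with the orthogonal projection of $\ZZ^n$ to $\Lambda^\perp$, and write $a\mapsto\bar a$ for the projection. Let $e_1,\dots,e_n$ be the standard basis of $\ZZ^n$. Let $\Pi$ be the convex hull of $0,\bar e_1,\dots,\bar e_n$, and put $E(m)=\#(m\Pi\cap\Gamma)$.

\begin{lemma}\label{lattice}
{\rm(i)} There is a linear section $\sigma:\Gamma\to\ZZ^n$ with $|\sigma b|\le C|\Lambda|^2|b|$.

{\rm(ii)} For $m\ge4(n+d)$ we have $E(m)\le C|\Lambda|m^{n-\rho}$ and
\[
E(m-d)-E(m-2d)\le\frac{CE(m)}m,\quad
E(m)-2E(m-d)+E(m-2d)\le\frac{CE(m)}{m^2}.
\]
\end{lemma}
\begin{proof}
(i) The lattice $\ZZ^n\cap\Lambda^\perp$ is dual to $\Gamma$ and has covolume $|\Lambda|$. It has a reduced basis $w_j$ with $|w_j|\ge1$ and $\prod|w_j|\le C|\Lambda|$. The dual basis $b_j$ of $\Gamma$ then satisfies $|b_j|\le C$. Likewise $\Lambda$ has a basis of vectors of length at most $C|\Lambda|$. So $b_j$ has a lift $\sigma b_j$ of length at most $C|\Lambda|$. Put $\sigma b=\sum\langle w_j,b\rangle\sigma b_j$.

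(ii) Let $k=n-\rho$. Stanley's theorem \cite{Stanley} on lattice polytopes gives
\[
E(m)=\sum_{i=0}^kh_i^*\binom{m+k-i}k,\qquad h_i^*\ge0.
\]
Comparing leading terms, $\sum h_i^*=k!\,{\rm vol}(\Pi)|\Lambda|\le C|\Lambda|$. This proves the first bound. The other two hold for each binomial coefficient separately.
\end{proof}

Fix such a $\sigma$, and put
\[
\lambda_i=\bu^{e_i-\sigma\bar e_i},\qquad\eta=\sum_{i=1}^nT_{\lambda_i}(r),\qquad K=\mathcal F_f(\lambda_1,\dots,\lambda_n).
\]
The exponents $e_i-\sigma\bar e_i$ lie in $\Lambda$, and $K$ is a differential field. Let $K[\Gamma]$ be the Laurent polynomial ring with monomials $x^b$, $b\in\Gamma$. Extend the derivation to it by $\partial x^b=\langle\sigma b,\xi\rangle x^b$. The $K$-linear evaluation map
\[
\ev:x^b\longmapsto\bu^{\sigma b}
\]
is a ring homomorphism commuting with differentiation.

For $0\ne Q\in K[\Gamma]$, let $T_Q$ be the characteristic function of the projective curve given by its coefficients. Then
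\begin{equation}\label{gauss}
T_{AB}=T_A+T_B+O(1).
\end{equation}
Indeed, if $A$ and $B$ are each scaled to have entire coefficients without common zeros, then so has $AB$. Moreover $\|AB\|$ and $\|A\|\|B\|$ are comparable, by compactness.

Put $G_\Lambda=\sum c_a\lambda^ax^{\bar a}$, so that $\ev G_\Lambda=\widetilde G(\bu)$. No subsum of $\widetilde G(\bu)$ vanishes, so the Newton polytope of $G_\Lambda$ is $d\Pi$.

Let $H={\rm Hom}(\Gamma,\CC^*)\subset\mathbb G_m^n$. Let $Z_\Lambda\subset\PP^n$ be the Zariski closure of the union of those cosets of $H$ on which $\widetilde G$ is zero or has a repeated factor. It is a proper subset, because the general fiber of the reduced hypersurface $[\widetilde G=0]$ over $\mathbb G_m^n/H$ is reduced. The specialization of $G_\Lambda$ at $z\notin S$ is the restriction of $\widetilde G$ to the coset $\lambda(z)H=\bu(z)H$. Hence $G_\Lambda$ has no repeated factor if $f$ is not contained in $Z_\Lambda$.

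\subsection{The key proposition}
We bound $N_\Sigma$ by Stepanov's method. The count of the ideal generated by two coprime polynomials follows the GCD estimates of \cite{CZ,LW}. The point here is that the coefficient of $\chi$ in \eqref{alt} does not depend on $m$.

\begin{proposition}\label{key}
There is an effectively computable $m_0=m_0(n,d)$ with the following property. Let $m\ge m_0$ be an integer, and suppose that $f$ is not contained in $Z_*\cup Z_\Lambda$. Then either
\begin{equation}\label{alt}
N_\Sigma\le m^{-3/4}T+C\chi+Cm\eta+o(T),
\end{equation}
or there is a nonzero $Q\in K[\Gamma]$, supported in $m\Pi$, with
\begin{equation}\label{relation}
\ev Q\equiv0\quad\text{and}\quad T_Q\le Cm^2(\chi+\eta)+o(T).
\end{equation}
\end{proposition}
\begin{proof}
Put $F=\partial G_\Lambda$. Suppose first that $F$ and $G_\Lambda$ have a common irreducible factor $A=\sum A_bx^b$. Since $G_\Lambda$ has no repeated factor, $A$ divides $\partial A$. Comparing Newton polytopes gives $\partial A=cA$ with $c\in K$. So all nonzero terms $A_b\bu^{\sigma b}$ have the same logarithmic derivative. There are at least two such terms, and hence some binomial $A_bx^b-c'A_{b'}x^{b'}$, with $c'\in\CC^*$, evaluates to zero. After multiplication by a monomial it is supported in $d\Pi\subset m\Pi$. By \eqref{gauss}, its characteristic function is at most $T_{G_\Lambda}+O(1)\le d\eta+O(1)$. Thus \eqref{relation} holds. From now on we assume that $F$ and $G_\Lambda$ are coprime.

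\smallskip
{\it Step 1: the spaces.} Put
\[
\beta=m^{-7/4},\qquad\tau=m^{-1/4},\qquad M=\Big\lfloor\frac{\log m}{16\beta}\Big\rfloor .
\]
For large $m_0$ we have $d\tau\le1$ and $m^{7/4}\le M\le m^2$. Let $g$ be a differential indeterminate over $K$. Let $\mathcal B\subset K[g,g',\dots]$ be the $\CC$-algebra generated by
\[
g^{(j)},\ (g\xi_i)^{(j)}\ \text{ of weight }j+1\quad(j\ge0),\qquad\lambda_i\ \text{ of weight }\tau .
\]
Put $h(t)=\dim\mathcal B_t$. Let $V(k,t)$ be the space of Laurent polynomials supported in $k\Pi$ with coefficients in $\mathcal B_t$. It has dimension $E(k)h(t)$. The derivation $g\partial$ maps $V(k,t)$ into $V(k,t+2)$. In particular, $G_\Lambda\in V(d,d\tau)$ and $gF\in V(d,3)$. Consider
\[
U(t)=G_\Lambda\,V(m-d,t-d\tau)+gF\,V(m-d,t-3)\subset V(m,t),
\]
and let $c(t)$ be its codimension. Write $E_i=E(m-id)$.

Suppose that $AG_\Lambda+BgF=0$, with $A$ and $B$ in these two spaces. By coprimality, $B=G_\Lambda B_1$ for some $B_1\in K[g,g',\dots][\Gamma]$. Newton polytopes add under multiplication, so $B_1$ is supported in $(m-2d)\Pi$. Fix a group ordering of $\Gamma$. The leading exponent of a nonzero such $B$ then lies in a fixed set of $E_2$ elements. Hence the pairs $(A,B)$ form a space of dimension at most $E_2h(t-3)$, and
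\[
c(t)\le E_0h(t)-E_1h(t-d\tau)-(E_1-E_2)h(t-3).
\]
By Lemma \ref{lattice}(ii) and $\beta\tau=m^{-2}$,
\begin{equation}\label{codim}
\widehat c\le\big(E_0-2E_1+E_2+d\beta\tau E_1+3\beta(E_1-E_2)\big)\widehat h\le Cm^{-2}E_0\widehat h .
\end{equation}

\smallskip
{\it Step 2: the auxiliary polynomial.} On $P\in V(m,t)$ we impose the conditions
\begin{equation}\label{conditions2}
(g\partial)^jP\in U(t+2j)\qquad(0\le j<M).
\end{equation}
Their number is at most $\psi(t)=\sum_{j<M}c(t+2j)$. For large $m_0$, \eqref{codim} gives
\[
\widehat\psi\le\beta^{-1}e^{2\beta M}\,\widehat c\le Cm^{-1/8}E_0\widehat h<\tfrac12E_0\widehat h .
\]
Put
\[
\mu_1=4(n+1)\beta^{-1}(\log\beta^{-1}+2)\le CM,\qquad\mu_2=4nm^2 .
\]
Call a standard monomial of $\mathcal B$ {\it good} if it has degree at most $\mu_2$ in the $\lambda_i$ and degree at most $\mu_1$ in the other generators. By Lemma \ref{markov} and \eqref{meandegree}, the good monomials have mass at least $\widehat h/2$. Therefore, for some $t$, \eqref{conditions2} has a solution $P\ne0$ whose coefficients are linear combinations of good monomials.

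Write $P=\sum_\alpha P_\alpha g^{[\alpha]}$ with $P_\alpha\in K[\Gamma]$. Choose $\alpha$ of maximal weight with $P_\alpha\ne0$, and put $Q=P_\alpha=\sum Q_bx^b$. Note that $|\alpha|\le\mu_1$.

\smallskip
{\it Step 3: its height.} Each $Q_b$ is a polynomial in the $\xi_i^{(j)}$ and the $\lambda_i$, of degree at most $\mu_2$ in the latter. So $Q_b$ is holomorphic outside $S$, and the mean of $\log^+\max_b|Q_b|$ on $|z|=r$ is at most $\mu_2\sum m_{\lambda_i}(\infty,r)+o(T)$.

Let $z_0\in S$, and replace $g$ by $(z-z_0)g$ in $P$. All generators $g^{(j)}$ and $(g\xi_i)^{(j)}$ then acquire coefficients holomorphic at $z_0$. By Lemma \ref{top}(i), the pole order of $(z-z_0)^{|\alpha|}Q_b$ at $z_0$ is at most $\mu_2$ times the sum of the pole orders of the $\lambda_i$. Consequently the projective curve with coordinates $1$ and the $Q_b$ has characteristic function at most
\begin{equation}\label{Theta}
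\Theta=\mu_1\chi+\mu_2\eta+o(T).
\end{equation}
In particular, \eqref{relation} holds if $\ev Q\equiv0$.

\smallskip
{\it Step 4: its zeros.} Suppose that $\ev Q\not\equiv0$. For $b\in m\Pi$, the vector $\sigma b$ is a convex combination of $0$ and the $m\sigma\bar e_i$. Hence $|\bu^{\sigma b}|\le\max_i\{1,|u_i/\lambda_i|\}^m$, and
\[
T_{\ev Q}\le\Theta+m(T+\eta)+O(1).
\]
Let $z_0\in\Sigma$. Both $\ev G_\Lambda$ and $\ev F$ vanish at $z_0$. Substitute for $g$ any germ with $g(z_0)\ne0$. All elements of $\mathcal B$ become holomorphic at $z_0$, so \eqref{conditions2} shows that $(g\frac d{dz})^j\ev P$ vanishes at $z_0$ for $j<M$. Thus $\ord_{z_0}\ev P\ge M$, and Lemma \ref{top}(ii) gives $\ord_{z_0}\ev Q\ge M$. By the First Main Theorem,
\[
MN_\Sigma\le\Theta+m(T+\eta)+O(1).
\]
Since $\mu_1\le CM$ and $M\ge m^{7/4}$, this and \eqref{Theta} prove \eqref{alt}.
\end{proof}

\section{Proof of the main theorem}\label{proofmain}

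\begin{proof}[Proof of the Main Theorem]
For (a), apply Theorem \ref{general} to $D=D_0+[G=0]$, for which $K_{\PP^n}+D$ has degree $d$. Let $P$ be a nonzero polynomial vanishing on the part of the exceptional set that lies over the chart $x_0\ne0$. Then \eqref{main} with $\kappa=1$ follows from \eqref{abc}.

For (b) and (c) we may assume that $f$ is not contained in $Z_*$. Apply Theorem \ref{borel} to the terms of $G(\bff)$ together with $-G(\bff)$. Every $x_i^d$ occurs in $G$, so these functions have no common zero, and their characteristic function is $dT+O(1)$. The terms vanish only on $S$. Therefore
\begin{equation}\label{reduction}
dT\le N^{(1)}_{G(\bff)}(0,r)+C_1(N_\Sigma+\chi)+o(T),
\end{equation}
with $C_1=C_1(n,d)$. Let $m$ be the least integer with $m\ge m_0$ and $C_1m^{-3/4}\le\epsilon/2$. Then $m\le C\epsilon^{-4/3}$.

\smallskip
{\it Proof of {\rm(b)}.} Let $\Lambda_0=\{a:\bu^a\in\mathcal F_f\}$, and let $\Lambda$ be its saturation. By hypothesis $T_{\bu^a}=o(T)$ for $a\in\Lambda$. So $\Lambda\ne\ZZ^n$ and $\eta=o(T)$.

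Monomials with distinct exponents modulo $\Lambda_0$ are linearly independent over $\mathcal F_f$, by the following argument of Kolchin \cite{Kolchin}. Take a shortest relation and normalize it to $1+\sum q_a\bu^a=0$, with $0\ne q_a\in\mathcal F_f$ and $a\notin\Lambda_0$. Its derivative is a shorter relation, so every $q_a\bu^a$ is constant. This contradicts $a\notin\Lambda_0$.

The field $K$ is algebraic over $\mathcal F_f$, so it is spanned over $\mathcal F_f$ by monomials with exponents in $\Lambda$. It follows that $\ev$ is injective on $K[\Gamma]$, which excludes \eqref{relation}. As $f$ is Zariski dense, Proposition \ref{key} applies and gives $N_\Sigma\le m^{-3/4}T+C\chi+o(T)$. Together with \eqref{reduction}, this proves (b).

\smallskip
{\it Proof of {\rm(c)}.} Put
\begin{equation}\label{Z}
Z=Z_*\cup\bigcup_{|\Lambda|\le(2m)^{n-1}}Z_\Lambda ,
\end{equation}
where $\Lambda$ runs over the finitely many proper saturated sublattices satisfying this bound. Let $f$ not be contained in $Z$. Define $\nu_0=n-2$ and $\nu_{\rho+1}=\nu_\rho+n+2+3\rho$. Then
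\[
\nu_n=\tfrac12(5n^2+3n-4)\le3n^2-1 .
\]
By \eqref{reduction} and $m\le C\epsilon^{-4/3}$, it suffices to prove
\begin{equation}\label{goal}
N_\Sigma\le m^{-3/4}T+Cm^{\nu_n}\chi+o(T).
\end{equation}

Starting from $\Lambda=\{0\}$, we construct saturated lattices of increasing rank $\rho$ satisfying
\begin{equation}\label{induction}
|\Lambda|\le(2m)^\rho,\qquad T_{\bu^a}\le Cm^{\nu_\rho}|a|\chi+o(T)\quad(a\in\Lambda).
\end{equation}
If $\rho=n$, then $N_\Sigma\le dT+O(1)\le Cm^{\nu_n}\chi+o(T)$, which gives \eqref{goal}.

Let $\rho<n$. By Lemma \ref{lattice} and \eqref{induction},
\[
\eta\le Cm^{2\rho+\nu_\rho}\chi+o(T),\qquad E(m)\le Cm^n .
\]
Apply Proposition \ref{key}. If \eqref{alt} holds, then so does \eqref{goal}. Otherwise take $Q$ as in \eqref{relation}, and scale it to have entire coefficients without common zeros. Choose a minimal vanishing subsum of the nonzero terms $Q_b\bu^{\sigma b}$. It has $q$ terms, where $2\le q\le E(m)$.

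After multiplication by a common factor, these terms become entire functions $\phi_b$ without common zeros. Outside $S$ we have $\ord\phi_b\le\ord Q_b$. Thus $N^{(q)}_{\phi_b}(0,r)\le q\chi+T_Q+O(1)$, and Theorem \ref{borel} gives $T_\phi\le q^2\chi+qT_Q+o(T)$. Taking the ratio of two terms, we find $b\in\Gamma$ with $0<|b|\le2m$ and
\begin{equation}\label{newmonomial}
T_{\bu^{\sigma b}}\le T_\phi+2T_Q+O(1)\le Cm^{n+2+2\rho+\nu_\rho}\chi+o(T).
\end{equation}
Here the term $q^2\chi$ is absorbed because $\nu_\rho\ge n-2$.

The lattice $\Lambda+\ZZ\sigma b$ has covolume $|\Lambda||b|\ge1$. Its saturation $\Lambda'$ has rank $\rho+1$ and covolume at most $(2m)^{\rho+1}$. Write $a\in\Lambda'$ as $a=s\,\sigma b+a_0$, with $s\in\mathbb Q$ and $a_0\in\Lambda\otimes\mathbb Q$. Projection to $\Lambda^\perp$ gives $|s||b|\le|a|$. Hence
\[
|s|\le|\Lambda||a|,\qquad|a_0|\le C|\Lambda|^2|a| .
\]
Clearing denominators and using \eqref{induction} and \eqref{newmonomial}, we get $T_{\bu^a}\le Cm^{\nu_{\rho+1}}|a|\chi+o(T)$. So \eqref{induction} holds for $\Lambda'$. The process stops after at most $n$ steps, and \eqref{goal} follows.
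\end{proof}

\section{Ramified curves and orbifolds}\label{last}

\begin{proof}[Proof of Theorem \ref{ramified}]
If $f$ is $\ell$-ramified, then $\chi\le\frac{n+1}\ell T+O(1)$. Apply the Main Theorem with $\epsilon'$ in place of $\epsilon$, where
\[
\epsilon'+\kappa(n+1)/\ell<\epsilon .
\]
In case (a), choose $\epsilon'$ so that this holds for the least integer $\ell>(n+1)/\epsilon$. In the other two cases take $\epsilon'=\epsilon/2$ and $C$ large enough. We obtain the second inequality of \eqref{RWineq} with a number smaller than $\epsilon$. The first then follows from $N_{G(\bff)}(0,r)\le dT+O(1)$.

For the last assertion, let $\ell<1/\epsilon$. First suppose that $\ell\ge2$, and put $G_\ell=G(x_0^\ell,\dots,x_n^\ell)$. Let $p$ be a general point of $\PP^n$. Since $n\ge2$, the polynomials $G_\ell$ and $\sum p_i\,\partial G_\ell/\partial x_i$ have a common zero $p'$. The curve $f_i=(p_i'+zp_i)^\ell$ is $\ell$-ramified of degree $\ell$, and $G(\bff)$ has a multiple zero at $0$. It violates \eqref{RWineq}, and its closure passes through a general point of $\PP^n$. If $\ell=1$, take a general line parametrized by $z^k$ so that $z=0$ maps to $[G=0]$. Then $G(\bff)$ has a zero of order $k$ at $0$, which violates \eqref{RWineq} for large $k$.
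\end{proof}

\begin{proof}[Proof of Theorem \ref{orbifold}]
Let $D=\sum D_i$, and let $A$ be ample. By Kodaira's lemma, $K_X+\Delta\sim_{\mathbb Q}2\epsilon A+B$ for some rational $\epsilon>0$ and some effective $\mathbb Q$-divisor $B$. Take $Z\subset J_kX$ from Theorem \ref{general}, and add to it the jets centered on the support of $B$.

An orbifold entire curve satisfies $N^{(1)}_f(D,r)\le\sum m_i^{-1}T_{D_i,f}(r)+O(1)$. If $f$ were non-constant and $j_kf(\CC)\not\subset Z$, then \eqref{abc} would give
\[
2\epsilon T_{A,f}(r)\le T_{K_X+\Delta,f}(r)+O(1)\le\epsilon T_{A,f}(r)+O(1).
\]
This is impossible, since $T_{A,f}(r)\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Cad} B. Cadorel, {\it Generalized algebraic Morse inequalities and Hasse--Schmidt jet differentials}, arXiv:2604.19207.

\bibitem{CDR} F. Campana, L. Darondeau and E. Rousseau, {\it Orbifold hyperbolicity}, Compos. Math. {\bf156} (2020); arXiv:1803.10716.

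\bibitem{CZ} P. Corvaja and U. Zannier, {\it Some cases of Vojta's conjecture on integral points over function fields}, J. Algebraic Geom. {\bf17} (2008), 295--333.

\bibitem{Dem} J.-P. Demailly, {\it Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. {\bf7} (2011), 1165--1207.

\bibitem{GHX} B. Guo, L. Hou and S.-Y. Xie, {\it A sharp second main theorem for entire curves on surfaces}, arXiv:2612.40979.

\bibitem{GNSW} J. Guo, K. D. Nguyen, C.-L. Sun and J. T.-Y. Wang, {\it Vojta's abc conjecture for algebraic tori and applications over function fields}, Adv. Math. (2025).

\bibitem{GW} J. Guo and J. T.-Y. Wang, {\it A complex case of Vojta's general abc conjecture and cases of Campana's orbifold conjecture}, arXiv:2209.11434.

\bibitem{HVX} D. T. Huynh, D.-V. Vu and S.-Y. Xie, {\it Entire holomorphic curves into projective spaces intersecting a generic hypersurface of high degree}, Ann. Inst. Fourier {\bf69} (2019), 653--671.

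\bibitem{Kolchin} E. R. Kolchin, {\it Algebraic groups and algebraic dependence}, Amer. J. Math. {\bf90} (1968), 1151--1164.

\bibitem{LW} A. Levin and J. T.-Y. Wang, {\it Greatest common divisors of analytic functions and Nevanlinna theory on algebraic tori}, J. Reine Angew. Math. {\bf767} (2020), 77--107.

\bibitem{NWY} J. Noguchi, J. Winkelmann and K. Yamanoi, {\it The second main theorem for holomorphic curves into semi-abelian varieties II}, Forum Math. {\bf20} (2008), 469--503.

\bibitem{OAI} OpenAI, {\it Vojta's conjecture and strong Bombieri--Lang}, preprint, December 2026.

\bibitem{RW04} M. Ru and J. T.-Y. Wang, {\it Truncated second main theorem with moving targets}, Trans. Amer. Math. Soc. {\bf356} (2004), 557--571.

\bibitem{RW} M. Ru and J. T.-Y. Wang, {\it Vojta's abc conjecture for entire curves in toric varieties highly ramified over the boundary}, arXiv:2410.19395.

\bibitem{Stanley} R. P. Stanley, {\it Decompositions of rational convex polytopes}, Ann. Discrete Math. {\bf6} (1980), 333--342.

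\bibitem{Vojta} P. Vojta, {\it Diophantine approximation and Nevanlinna theory}, in: Arithmetic Geometry, Lecture Notes in Math. {\bf2009}, Springer, 2011, 111--224.

\end{thebibliography}
\end{document}
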